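# Hopf algebras of dimension $pqr$ are semisimple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of characteristic zero, every Hopf algebra whose dimension is a product of three distinct primes is semisimple. We also prove that the square of the antipode of any odd-dimensional Hopf algebra has odd order.

## 1. Introduction

All Hopf algebras are finite-dimensional over an algebraically closed field of characteristic zero. Andruskiewitsch [A, Question 6.5] asked whether those of square-free dimension are semisimple. The best previous results are as follows.

- **One or two primes.** Zhu [Z] settled dimension $p$, and Ng [N1] dimension $2p$. For odd primes $p<q$, dimension $pq$ was settled for $q\le 2p+1$ by Etingof and Gelaki [EG2] and for $q\le 4p+11$ by Ng [N2]. Zhen, Liu and Yu [ZLY] recently settled all dimensions $pq$.
- **Three primes.** Fukuda [F] settled dimension $30$. Beattie and García [BG] excluded nonsemisimple examples with the Chevalley property, and listed dimensions $42$, $66$, $70$, $78$ as open.
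- **Quasitriangular Hopf algebras.** The answer is positive, by Natale [Na] in odd dimension and by Bao, Yu and Zheng [BYZ] in general.

We settle the case of three primes without any restriction.

**Theorem A.** *Every Hopf algebra whose dimension is a product of three distinct primes is semisimple.*

With the semisimple classification in [ENO, §9], this classifies all Hopf algebras of dimension $pqr$: they are the bismash products attached to exact factorizations of groups of order $pqr$. We do not settle square-free dimensions with four or more prime factors.

Our second theorem needs no square-freeness.

**Theorem B.** *If $\dim H$ is odd, then $S^2$ has odd order. Moreover, $\dim H$ and the quasi-exponent of $H$ in the sense of [EG1] have the same prime divisors.*

By [KR], the Drinfeld double of every odd-dimensional Hopf algebra is therefore ribbon. Theorem B also gives a new proof for odd $pq$, since a counterexample would have $\operatorname{ord}S^2=2p$ [N2, Lemma 2.1].

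**Method and credit.** We use cyclic rotations of tensor powers. Their traces are Frobenius–Schur indicators. Congruences for indicators gave Cauchy's theorem for semisimple Hopf algebras in [KSZ]. For nonsemisimple indicators and their linear recurrences, see [KMN, S]. Our main new step is to take $\ell$-adic limits of tensor powers. The counting argument in Lemma 5.3 adapts that of [ZLY], and is related to [HU].

## 2. Preliminaries

We may assume that the field is $\mathbb C$. Fix embeddings $\overline{\mathbb Q}_\ell\subset\mathbb C$. Divisibility refers to algebraic integers. We use two elementary facts freely.

- If $A,A'$ are commuting operators of finite order and $A'$ has $\ell$-power order, then $\operatorname{Tr}(AA')\equiv\operatorname{Tr}A$ modulo every prime above $\ell$.
- A nonzero algebraic integer divisible by $m$ has a conjugate of modulus at least $m$.

Let $B$ be a Hopf algebra, with group of grouplikes $G(B)$. For $a\in G(B)$ and $\beta\in G(B^*)$, define commuting automorphisms
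$$I_a(h)=aha^{-1},\qquad C_\beta(h)=\beta(h_1)h_2\beta^{-1}(h_3).$$
Write $P(V)$ for the projective cover of $V$. We need the following known facts. For (F1)–(F3), see [R].

**(F1)** (Nichols–Zoeller.) Relative Hopf modules, in particular $B$ itself, are free over Hopf subalgebras.

**(F2)** (Radford.) $S^4=I_gC_\alpha^{-1}$, where $g,\alpha$ are the distinguished grouplikes. A right integral of $B^*$ defines a nondegenerate form with $\langle x,y\rangle=\langle\theta y,x\rangle$, where $\theta(y)=\alpha(y_1)S^2(y_2)$.

**(F3)** (Larson–Radford.) If $B$ is not semisimple, neither is $B^*$, and $\operatorname{Tr}(h\mapsto S^2(hx))=0$ for all $x$. In that case, if $P$ is projective and $\psi\in\operatorname{End}_{\mathbb C}P$ is invertible with $\psi(hx)=S^2(h)\psi(x)$, then $\operatorname{Tr}\psi=0$ [N2, Lemma 1.3].

**(F4)** For simple $V$, $\operatorname{Soc}P(V)\cong\mathbb C_{\alpha^{-1}}\otimes{}^{\vee\vee}V$. If $V$ is indecomposable and $\mathbb C_\gamma\otimes V\cong V$, then $\operatorname{ord}\gamma$ divides $\dim V$ [N2, Lemmas 1.1, 1.4].

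**(F5)** In square-free dimension there are no nontrivial skew-primitive elements [AN, Proposition 1.8], hence no nonsplit extensions between one-dimensional modules. So if such a $B$ is not semisimple, $P(\mathbb C)$ has a composition factor of dimension greater than $1$.

### Grothendieck rings

Let $\mathcal G=\mathcal G(B)$ be the Grothendieck ring of modules, and $\mathcal K=\mathcal K(B)$ the split Grothendieck group of projective modules. Subscripts denote extension of scalars. Write $P\mapsto\overline P$ for the natural map $\mathcal K\to\mathcal G$. Then $\mathcal K$ is a $\mathcal G$-bimodule and a nonunital ring, with $PQ=\overline PQ=P\overline Q$. Representations of $\mathcal G$ are applied to $\mathcal K$ through this map.

Characters embed $\mathcal G_{\mathbb C}$ in $B^*$. The regular character divided by $\dim B$ is an idempotent $e_B$, with $Xe_B=e_BX=(\dim X)e_B$. Dually, we have a cocommutative idempotent $e_{B^*}\in B$. For a module $X$ put
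$$\operatorname{tr}X=\frac{\operatorname{Tr}(B^*\ni f\mapsto\chi_Xf)}{\dim B}=\dim(e_{B^*}X)\in\mathbb Z.$$
For an idempotent $\eta\in B^*$ put $\operatorname{rk}\eta=\dim\eta B^*$. This equals $\dim B^*\eta$, because the regular character is $S$-invariant. By integrality of $\operatorname{tr}$,
$$\ell\mid\dim B,\quad \eta=\eta^2\in\mathcal G_{\mathbb Z_\ell}\quad\Longrightarrow\quad \ell\mid\operatorname{rk}\eta.\tag{2.1}$$
For a group $\Gamma$ of grouplikes, $e_\Gamma$ denotes its average.

For $y\in G(B)$ define
$$\omega_y(X)=\operatorname{Tr}(y|_X),\qquad Z_y=\sum_{V\text{ simple}}\omega_{y^{-1}}(V)P(V)\in\mathcal K_{\mathbb C}.$$
Under the perfect pairing $\dim\operatorname{Hom}$, the element $Z_y$ represents $\omega_{y^{-1}}$. Rigidity and Frobenius reciprocity give
$$XZ_y=Z_yX=\omega_y(X)Z_y,\qquad [Be_{\langle y\rangle}]=\frac1{\operatorname{ord}y}\sum_{x\in\langle y\rangle}Z_x.\tag{2.2}$$
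Using the composition factors of the bimodule $B$, and then (2.2), we get
$$\operatorname{Tr}(h\mapsto xhy^{-1})=\omega_x(Z_y)=\begin{cases}\operatorname{Tr}I_y=\operatorname{Tr}I_x,&\omega_x=\omega_y,\\0,&\omega_x\ne\omega_y.\end{cases}\tag{2.3}$$

**Lemma 2.1.** *Let $\varphi$ be a Hopf automorphism of finite order fixing a grouplike $l$ of prime order $p$.*

*(a) $\operatorname{Tr}(h\mapsto\varphi(h)l)\in\{0,\operatorname{Tr}\varphi\}$.*

*(b) If $p\nmid\operatorname{ord}\varphi$ and $\operatorname{Tr}(\varphi I_l)=0$, then $p^2\mid\operatorname{Tr}\varphi$.*

*Proof.* Put $T_{ij}=\operatorname{Tr}(h\mapsto l^i\varphi(h)l^{-j})$ for $i,j\in\mathbb Z/p$. By (2.3) in $B\rtimes\langle\varphi\rangle$, either $T_{ij}=0$ or $T_{ij}=T_{ii}=T_{jj}$. This proves (a).

In (b), Galois conjugation gives $T_{jj}=0$ for $j\ne0$. Hence $T_{ij}=0$ unless $i=j=0$. On $Be_{\langle l\rangle}$, the operator $\varphi$ therefore has trace $(\operatorname{Tr}\varphi)/p$, while $l\varphi$ has trace $0$. These traces are congruent above $p$, and $p$ is unramified in $\mathbb Q(\operatorname{Tr}\varphi)$. ∎

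## 3. Rotations and $\ell$-adic limits

Call $(a,\beta)\in G(B)\times G(B^*)$ a *pair* if $S^2=I_a^{-1}C_\beta$; compare [KR, CM]. Put $z=\beta(a)$. The condition gives $aS(h_1)a^{-1}\beta(h_2)=\beta(h_1)S^{-1}(h_2)$, and hence
$$h_3aS(h_1)\beta(h_2)=\beta(h)a,\qquad h_1a^{-1}S^{-1}(h_3)\beta(h_2)=\beta(h)a^{-1}.\tag{3.1}$$

Let $X^\beta=\{x:hx=\beta(h)x\text{ for all }h\}$. On $(X\otimes Y)^\beta$, the operator $1\otimes h$ agrees with $S(h_1)\beta(h_2)\otimes1$. So by (3.1), the map
$$x\otimes y\longmapsto y\otimes ax\tag{3.2}$$
is an isomorphism $(X\otimes Y)^\beta\to(Y\otimes X)^\beta$. In particular, $(Y^{\otimes m})^\beta$ carries the rotation
$$\rho(y^1\otimes\cdots\otimes y^m)=y^2\otimes\cdots\otimes y^m\otimes ay^1,\qquad\rho^m=z.$$

For projective $Y$ put
$$\lambda(Y)=\dim Y^\beta,\qquad\nu_m(Y)=\operatorname{Tr}\rho.$$
Thus $\nu_1=z\lambda$. Each $\nu_m$ is additive, since $\rho$ fixes no mixed summand of $(Y\oplus Y')^{\otimes m}$. By (3.2), $\nu_m(XY)=\nu_m(YX)$. Extend these functions linearly to $\mathcal K_{\mathbb C}$.

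Let $R\in B^*\otimes B$ be the canonical element. Identifying this algebra with the convolution algebra $\operatorname{End}B$, we have $R^m(h)=h_1\cdots h_m$. Let $\mu_\zeta(Y)$ be the algebraic multiplicity of $\zeta$ as an eigenvalue of $R$ on $B^*\otimes Y$. This defines a linear function on $\mathcal G$.

**Lemma 3.1.** *Let $E$ be a finitely generated field of characteristic zero, and $\zeta\in E$ a root of unity of order divisible by a prime $\ell$. There is a constant $C$ such that, for every operator $A$ defined over $E$ and every $j\ge C$, the multiplicity of $\zeta$ in $A^{\ell^j}$ is divisible by $\ell^{j-C}$.*

*Proof.* If $\xi^{\ell^j}=\zeta$, then $E(\xi)$ contains all $\ell^{j+1}$-th roots of unity. Since $E\cap\overline{\mathbb Q}$ is a number field, $\ell^{j-C}$ divides $[E(\xi):E]$ for a suitable $C$. Factor the characteristic polynomial of $A$ over $E$. ∎

**Lemma 3.2.** *Let $\ell$ be a prime.*

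*(a) Given a pair with $\ell\mid\operatorname{ord}z$, we have $\lambda(Y^{\ell^j})\to0$ in $\mathbb Z_\ell$ for every projective module $Y$. Moreover, $\lambda$ vanishes on the idempotents of $\mathcal K_{\mathbb Z_\ell}$.*

*(b) If $\zeta$ is a root of unity with $\ell\mid\operatorname{ord}\zeta$, then $\mu_\zeta$ vanishes on the idempotents of $\mathcal G_{\mathbb Z_\ell}$.*

*Proof.* All data are defined over a finitely generated field. For (a), apply Lemma 3.1 to $\rho$.

For (b), let $\sigma$ cyclically permute the factors $Y$ of $B^*\otimes Y^{\otimes m}$. Then $(R_{01}\sigma)^m=R_{01}\cdots R_{0m}$, which is the action of $R$. Lemma 3.1 gives $\mu_\zeta(Y^{\ell^j})\to0$.

In either case, given an idempotent $\eta$ and $k\ge1$, choose an actual module $Y\equiv\eta\pmod{\ell^k}$. All powers of $Y$ are congruent to $\eta$, so the value at $\eta$ is divisible by $\ell^k$. ∎

### A quadratic extension

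For a Hopf algebra $H$, let $\tau$ be the $2$-part of $S^2$. By (F2),
$$S^2=\tau I_a^{-1}C_\beta\quad\text{with }a\in\langle g\rangle,\ \beta\in\langle\alpha\rangle\text{ of odd order}.\tag{3.3}$$
If $\tau=\mathrm{id}$, then $(a,\beta)$ is a pair.

Suppose $|G(H^*)|$ is odd. Then $\tau^2=I_c$, where $c$ is the $2$-part of $g$. Adjoin a grouplike $w$ with $whw^{-1}=\tau(h)$ and $w^2=c$, to obtain a Hopf algebra
$$\widetilde H=H\oplus Hw.$$
Extend the characters of $H$ by $w\mapsto1$. Then $G(\widetilde H^*)=G(H^*)\times\langle\chi\rangle$, where $\chi$ is central, trivial on $H$, and $\chi(w)=-1$.

Both $(aw^{-1},\beta)$ and $(aw^{-1},\beta\chi)$ are pairs for $\widetilde H$. Denote their functions by $\lambda$ and $\lambda_-$, so that $\lambda_-(P)=\lambda(\chi P)$. For the second pair, $z=-\beta(a)$ has even order. So Lemma 3.2(a) applies to $\lambda_-$ with $\ell=2$.

*Proof of the first part of Theorem B.* Let $n=\dim H$ be odd. Then $c=1$, and $t=\operatorname{Tr}\tau$ is an odd integer. The projective module $Y=\widetilde H(1+w)$ has class $(Z_1+Z_w)/2$, with $\dim Y=n$ and $\omega_w(Y)=t$. By (2.2),
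$$2Y^m=n^{m-1}Z_1+t^{m-1}Z_w.$$
Exactly one indecomposable projective has nonzero $\lambda_-$, and its head is one-dimensional. Hence
$$2\lambda_-(Y^m)=n^{m-1}\pm t^{m-1},$$
with a sign independent of $m$. Let $m=2^j\to\infty$. In $\mathbb Z_2$ we obtain $0=n^{-1}\pm t^{-1}$. Thus $|t|=n$, and $\tau=\mathrm{id}$. ∎

## 4. The arithmetic of indicators

In this section $B$ has a pair $(a,\beta)$. Let $D=B^{*\mathrm{cop}}\bowtie B$ be its double, with the conventions of [K]:
$$hf=f(S^{-1}(h_3)\,\cdot\,h_1)\,h_2,\qquad u=\sum_ib^iS^{-1}(b_i).$$
Here $b_i,b^i$ are dual bases and $u$ is the Drinfeld element.

Checking on $B$ and on $B^*$ shows that $S_D^2$ is conjugation by $(\beta a)^{-1}$. So $(\beta a)^{-1}$ is a pivot, $v=u\beta a$ is central, and $v^{-1}$ is a balancing for the braiding.

Choose left integrals $\Lambda\in B$ and $\phi\in B^*$ with $\phi(\Lambda)=1$. Then $\phi_D(fh)=f(\Lambda)\phi(S^{-1}h)$ is a right integral of $D^*$. Put $\mathsf t(x)=\phi_D((\beta a)^{-1}x)$. Since $D$ is unimodular, $\mathsf t$ defines a modified trace [BBG, Theorem 1]. In particular, there is an additive function $\mathsf d:\mathcal K(D)\to\mathbb C$ such that
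$$\mathsf d(De)=\mathsf t(e)\quad(e^2=e),\qquad\mathsf d(P\otimes X)=\mathsf d(P)\operatorname{Tr}((\beta a)^{-1}|_X).\tag{4.1}$$

**Lemma 4.1.**

*(a) The eigenvalues of $R$ are those of $z^{-1}v$. They are roots of unity.*

*(b) For fixed $Y\in\mathcal K_{\mathbb C}$, $\nu_m(Y)$ is a linear function of $R^m$. Also, $\nu_m(B)=C\,\mathsf t((z^{-1}v)^m)$ for a constant $C$.*

*(c) If $\eta$ is an idempotent in the image of $\mathcal K_{\mathbb C}\to\mathcal G_{\mathbb C}$, there is a projective $D$-module of dimension $\operatorname{rk}\eta$.*

*Proof.* (a) We have $v=\sum_i(b^i\beta)S(b_ia^{-1})$. Since $v$ is central, the linear bijection $f\otimes h\mapsto fS(h)$ sends $R'^m$ to $v^m$, where $R'=R(\beta\otimes a^{-1})$. With $L(h)=h_1\beta(h_2)$,
$$R'^m(h)=z^mL(R^m(ha^{-1})).$$
So $R$ and $z^{-1}v$ have the same minimal polynomial. The eigenvalues of $u$ are roots of unity [EG1], and $u$ commutes with $\beta a$.

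(b) The element $\Lambda'=\beta^{-1}(\Lambda_1)\Lambda_2$ spans $B^\beta$. The map $x\mapsto\Lambda'\cdot(x\otimes1)$ identifies $B^{\otimes(m-1)}$ with $(B^{\otimes m})^\beta$, with inverse $\mathrm{id}\otimes\phi$. It turns $\rho$ into
$$x^1\otimes\cdots\otimes x^{m-1}\mapsto\phi(a\Lambda'_1x^1)\,\Lambda'_2x^2\otimes\cdots\otimes\Lambda'_{m-1}x^{m-1}\otimes\Lambda'_m.$$
For an idempotent $e\in B$, compose with $x^1\mapsto x^1e$ and take the trace. This gives
$$\nu_m(Be)=\phi(aR^m(\Lambda')e).$$
On the other hand, the proof of (a) gives
$$\mathsf t(v^m)=z^m\phi\big(aL(R^m(\Lambda'a^{-1}))\big).$$
Now $\Lambda'a^{-1}$, $L(a)$ and $\phi\circ L$ are nonzero multiples of $\Lambda'$, $a$ and $\phi$ respectively. This proves (b).

(c) Identify $M=D\otimes_B\mathbb C_\beta$ with $B^*$. For projective $P$, let $B$ act on $\operatorname{End}P$ by $h\cdot A=h_1AS^{-1}(h_3)\beta(h_2)$. This module is projective. By (3.1), there are $B$-maps
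$$\mathbb C_\beta\to\operatorname{End}P\to M,\qquad1\mapsto a^{-1},\qquad A\mapsto\operatorname{Tr}_P(\,\cdot\,A).$$
So right multiplication by $\chi_P(\,\cdot\,a^{-1})$ is a $D$-endomorphism of $M$ that factors through the projective module $D\otimes_B\operatorname{End}P$. By linearity, right multiplication by the idempotent $\eta(\,\cdot\,a^{-1})$ also factors through a projective. Its image is the required module. ∎

**Lemma 4.2.** *Let $Y\in\mathcal K_{\mathbb C}$ have algebraic integer coefficients, with $\lambda(Y)=1$ and $Y^2=FY$, $F\ne0$.*

*(a) The sequence $\nu_m(Y)$ is periodic.*

*(b) All Galois conjugates of $F$ generate the same ideal.*

*(c) If a prime $\ell$ divides $F$, then $\ell$ divides every period of $\nu_m(Y)$.*

*Proof.* For a prime $\ell$, the $\ell$-th power of the rotation for $P^{\otimes\ell m}$ is the rotation for $(P^{\otimes\ell})^{\otimes m}$. Also, the $\ell$-th power map of a ring is additive modulo $\ell$ and commutators. Writing $\nu_m=\nu_m(Y)$, we get
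$$\nu_{\ell m}^{\,\ell}\equiv\nu_m(Y^\ell)=F^{\ell-1}\nu_m\pmod\ell.\tag{4.2}$$

(a) Choose $M$ with $R^M$ unipotent. By Lemma 4.1, $x\mapsto\nu_x$ agrees on each residue class modulo $M$ with a polynomial $f$ having algebraic coefficients. Fix $m$ in that class. Infinitely many primes $\ell\equiv1\pmod M$ split completely in a number field containing $F$ and these coefficients. For almost all of them, (4.2) gives $f(0)\equiv f(\ell m)\equiv\nu_m$ modulo a prime above $\ell$. Hence $\nu_m=f(0)$.

(b) Take a Galois number field containing $F$, all $\nu_m$, and a primitive $M$-th root of unity. Let $\sigma$ be an automorphism, raising that root to the power $k>0$. At almost all primes with Frobenius $\sigma$, (4.2) with $m=1$ gives $\sigma(\nu_k)\equiv z\,\sigma(F)/F$. By Chebotarev's theorem this is an equality. Thus every $\sigma(F)/F$ is integral.

(c) Otherwise $\nu_{\ell^j}=\nu_1=z$ for some $j\ge1$, contradicting (4.2). ∎

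*Proof of the second part of Theorem B.* By the first part, $H$ has a pair. Let $\ell$ be a prime.

If $\ell\nmid\dim H$, then $e_H\in\mathcal G_{\mathbb Z_\ell}$. By Lemma 3.2(b), no eigenvalue of $R$ has order divisible by $\ell$. If $\ell\mid\dim H$, then some eigenvalue does, by Lemmas 4.1(b) and 4.2 with $Y=H$.

The quasi-exponent is the least common multiple of the orders of the eigenvalues of $u=v(\beta a)^{-1}$. The orders of $a$, $\beta$ and $z$ divide both $\dim H$ and the quasi-exponent [EG1, Proposition 2.5]. Lemma 4.1(a) now gives the result. ∎

### Schur elements

The following is needed only in even dimension. It is a version of the formal codegrees of [O].

The pairing $\lambda(PX)$ on $\mathcal K\times\mathcal G$ is perfect. Indeed, the basis dual to the simple modules $V$ consists of indecomposable projectives $Q_V$, with $\dim Q_V=\dim P(V)$.

Let $\pi:\mathcal G_{\mathbb C}\to M_d(\mathbb C)$ be irreducible, realized so that $\mathcal G$ acts by matrices of algebraic integers. Define $Y_A^\pi\in\mathcal K_{\mathbb C}$ by
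$$\lambda(Y^\pi_AX)=\operatorname{Tr}(A\pi(X)).$$
The map $A\mapsto Y_A^\pi$ is a bimodule map. So $\pi(Y^\pi_A)=F_\pi A$ for an algebraic integer $F_\pi$, and the other irreducible representations kill $Y^\pi_A$.

If $F_\pi\ne0$, then $A\mapsto\overline{Y^\pi_A}/F_\pi$ identifies $M_d(\mathbb C)$ with a direct factor of $\mathcal G_{\mathbb C}$. Lemma 4.2(b), with $Y=Y^\pi_{E_{11}}$, then applies to $F_\pi$.

For $\pi=\omega_y$, comparison with $Z_y$ gives $F_\pi=\gamma(y)\operatorname{Tr}I_y$ for some $\gamma\in G(B^*)$. In particular, $F_{\dim}=\dim B$.

Let $m_\pi>0$ be the composition multiplicity of $\pi$ in $B^*$. Define $U\in\mathcal K$ by $\lambda(UX)=\operatorname{tr}X$. Then $U=\sum_\pi m_\pi Y^\pi_{\mathrm{id}}/\dim B$, so
$$\pi(U)=\frac{m_\pi F_\pi}{\dim B}\,\mathrm{id},\quad\text{and this scalar is an algebraic integer.}\tag{4.3}$$

**Lemma 4.3.** *All conjugates of $F_\pi$ have modulus at most $\dim B$. If $|F_\pi|=\dim B$, then $\pi=\omega_y$ for a central grouplike $y$.*

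*Proof.* The identity $\sum_V\operatorname{Tr}(A\pi(V))\pi(Q_V)=F_\pi A$ gives $\pi(\sum_VVQ_V)=dF_\pi\,\mathrm{id}$. By Perron–Frobenius, the eigenvalues of the class of a module are bounded by its dimension. So $d|F_\pi|\le\dim B$, and likewise for the conjugates of $\pi$.

If $|F_\pi|=\dim B$, then $d=1$, $|\pi(V)|=\dim V$ and $|\pi(Q_V)|=\dim Q_V$ for all $V$. Equality in the triangle inequality shows that $y(V)=\pi(V)/\dim V$ is constant on blocks. It also shows that $y(V'')=y(V)y(V')$ for every composition factor $V''$ of $V\otimes V'$. These scalars define a central grouplike. ∎

## 5. Square-free dimension

The next two propositions constrain the eigenvalues of $R$ in opposite directions.

**Proposition 5.1.** *Let $H$ have square-free dimension $n$ and a pair. Let $l\in G(H)$ have prime order $p$. Then $\operatorname{Tr}I_l$ is nonzero and divisible by $p$. If a prime $q$ does not divide $\operatorname{Tr}I_l$, no eigenvalue of $R$ has order divisible by $pq$.*

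*Proof.* Let $Y=He_{\langle l\rangle}$. We have $\omega_l\ne\dim$, since the regular character vanishes at $l$. By (2.2) and (2.3),
$$\omega_l(Y)=\frac kp\operatorname{Tr}I_l\quad\text{for some }1\le k<p.$$
Above $p$, this is congruent to $\dim Y=n/p$, so it is a unit there. This proves the first assertion.

Let $\eta\in\mathcal G_{\mathbb Q}$ be the sum of the distinct Galois conjugates of the idempotent $\overline{Z_l}/\operatorname{Tr}I_l$. By (2.2), $\overline Y$ is a combination of these orthogonal idempotents and $e_H$, with coefficients that are units of $\mathbb Z_p[\zeta_p]$. Thus $\overline Y^{(p-1)p^j}\to e_H+\eta$, and $e_H+\eta\in\mathcal G_{\mathbb Z_p}$.

The prime $q$ is unramified in $\mathbb Z[\zeta_p]$. By Lemma 4.2(b), $\operatorname{Tr}I_l$ is therefore a unit at every prime above $q$, so $\eta\in\mathcal G_{\mathbb Z_q}$.

If $pq\mid\operatorname{ord}\zeta$, Lemma 3.2(b) gives $\mu_\zeta(e_H+\eta)=\mu_\zeta(\eta)=0$. Hence $\mu_\zeta(H)=0$. ∎

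**Proposition 5.2.** *Let $H$ be nonsemisimple, with square-free dimension $n$ and a pair. For each prime $q\mid n$, some eigenvalue of $R$ has order divisible by both $q$ and another prime.*

*Proof.* Suppose that the order of each eigenvalue is a power of $q$ or prime to $q$. By Lemmas 4.1(b) and 4.2(a),
$$\nu_m(H)=C\sum_\zeta\mathsf d(D_\zeta)\zeta^m,$$
where $D_\zeta$ is the generalized $\zeta$-eigenspace of $z^{-1}v$ on $D$. By Lemma 4.2(c), we can fix $\xi\ne1$ of $q$-power order with $\mathsf d(D_\xi)\ne0$.

*Step 1: $r_0=\operatorname{rk}e_H$ is prime to $q$.* Put
$$a_m=\frac1n\operatorname{Tr}(R^m|_{H^*\otimes H})=\chi_H(R^m(e_{H^*})).$$
Then $a_1=r_0$ and $|a_m|\le n$. Since $e_{H^*}$ is cocommutative, $a_m$ is the trace of a cyclic permutation on $e_{H^*}H^{\otimes m}$. So it is an algebraic integer. As in (4.2), $a_{\ell m}^\ell\equiv n^{\ell-1}a_m\pmod\ell$ for primes $\ell$.

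Choose a multiple $M=q^kM'$ of $n$, with $q\nmid M'$ and $R^M$ unipotent. Choose $m,m'>0$ whose residues modulo $(q^k,M')$ are $(1,0)$ and $(0,1)$. Every eigenvalue satisfies $\zeta^m+\zeta^{m'}=\zeta+1$, so
$$a_m+a_{m'}=r_0+n.$$
The two summands lie in cyclotomic fields of coprime conductors, so both are rational integers. The congruence gives $(n/q)\mid a_m$ and $q\mid a_{m'}$. Also, $0<r_0\le a_m<n$, the last inequality because $\xi^m\ne1$. If $q\mid r_0$, then $n\mid a_m$, which is impossible.

*Step 2.* By Lemma 4.1(c), there is a projective $D$-module $X$ of dimension $r_0$. By (F3) and (4.1), $\mathsf d(X\otimes P)=0$ for all projective $P$.

Let $m=q^j$. On $X^{\otimes m}\otimes P$, compose the braid $\sigma_m^2\sigma_{m-1}\cdots\sigma_1$ with the balancing $v^{-1}$ on the first factor. The $m$-th power of this braid is the full twist. So the $m$-th power of our operator is
$$v^{-1}|_{X^{\otimes m}\otimes P}\circ(1\otimes v|_P).$$

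Let $\Pi$ be the projection of $\mathcal K(D)$ onto the span of the indecomposable projectives on which $z^{-1}v$ has eigenvalue $\xi$. For any other eigenvalue $\zeta$, the order of $\zeta/\xi$ is divisible by $q$. Apply Lemma 3.1 to our operator on $\operatorname{Hom}_D(X^{\otimes m}\otimes P,V)$, for $P$ indecomposable and $V$ simple. It gives
$$r_0^mD_\xi=\Pi(X^mD)\equiv X^m\Pi(D)\pmod{q^{j-C'}\mathcal K(D)},$$
with $C'$ independent of $j$.

Apply $\mathsf d$. Since $q\nmid r_0$, the number $\mathsf d(D_\xi)$ is divisible by every power of $q$ in the free abelian group $\mathsf d(\mathcal K(D))$. So it is zero, a contradiction. ∎

### Counting double cosets

Let $B$ be a Hopf algebra such that $\Gamma=G(B^*)$ has square-free order, not divisible by a prime $q$. Suppose $\dim B=\kappa q|\Gamma|$.

Let $O_0=\Gamma,O_1,\dots,O_s$ be the orbits of $\Gamma\times\Gamma$ on the simple modules. Their sums $v_j$ form a basis of $\mathcal A=e_\Gamma\mathcal G_{\mathbb Q}e_\Gamma$. For $V\in O_j$, let $\gamma_j$ be the order of its stabilizer under left tensoring, and put
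$$T_j=\frac{\gamma_j}{|\Gamma|}v_j,\qquad k_j=\dim T_j,\qquad\delta_j=\frac{\dim P(V)}{\gamma_j}.$$
Thus $T_j=e_\Gamma Y_j$, where $Y_j$ is a sum of representatives of the left orbits in $O_j$. Decomposing the regular module gives
$$\sum_j\delta_jT_j=\kappa q\,e_B,\qquad\sum_j\delta_jk_j=\kappa q.\tag{5.1}$$

By (F4), $\gamma_j$ divides $\dim V$ and $\dim P(V)$. If $\delta_j=1$, then $V$ is projective of dimension $\gamma_j$. Moreover:
$$\text{if }j\ge1\text{ and }\delta_j\le2,\text{ then }V\text{ is not a composition factor of }P(\mathbb C).\tag{5.2}$$
Indeed, in that case $P(V)$ has no composition factors besides its head and socle. Hence $[P(\mathbb C):V]=[P(V):\operatorname{Soc}P(\mathbb C)]=0$.

**Lemma 5.3.** *Let $\mathcal A_0$ be a direct factor of $\mathcal A$ that contains $e_B$ and whose identity is a primitive idempotent of $\mathcal G_{\mathbb Z_q}$. There are integers $u_j\ge0$ with*
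$$\sum_{j\ge1}\delta_ju_j=\kappa(\dim\mathcal A_0-1),$$
*such that $u_j=0$ only if $T_j$ acts on $\mathcal A_0$ as the scalar $k_j$. In particular, if $\mathcal A_0=\mathcal A$, then $u_j\ge1$ for all $j\ge1$.*

*Proof.* Right multiplication by $T_j$ has a nonnegative integer matrix in the basis $(v_i)$, and the powers of $T_j/k_j$ are bounded. The corner of $\mathcal G_{\mathbb Z_q}$ at a primitive idempotent is local. So the eigenvalues of $T_j$ on $\mathcal A_0$ are congruent to $k_j$ above $q$. Define $u_j$ by
$$qu_j=k_j\dim\mathcal A_0-\operatorname{Tr}(T_j|_{\mathcal A_0}).$$
It is a nonnegative integer, and vanishes only if $T_j=k_j$ on $\mathcal A_0$. Since $e_B$ spans a one-dimensional ideal, the formula follows from (5.1). ∎

**Corollary 5.4.** *If $\dim H$ is square-free and $\dim H/|G(H^*)|$ is prime, then $H$ is semisimple.*

*Proof.* By (2.1), $e_\Gamma$ is primitive. Lemma 5.3, with $\kappa=1$ and $\mathcal A_0=\mathcal A$, forces $\delta_j=1$ for $j\ge1$. Apply (5.2) and (F5). ∎

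## 6. Proof of Theorem A

Suppose that $H$ is nonsemisimple and that $n=\dim H$ is a product of three distinct primes. Put $G=G(H)$, $\Gamma=G(H^*)$ and $N=\operatorname{ord}S^2>1$. We have three reductions.

1. Proper Hopf quotients of $H$ and $H^*$ are semisimple, by [Z, N1, ZLY].
2. Each of $|G|$ and $|\Gamma|$ is $1$ or prime, by Corollary 5.4.
3. $N$ is not a power of a prime $p$ dividing $|G||\Gamma|$. For if $|G|=p$, say, then $S^2$ has trace zero on $He_G$ by (F3), although $p\nmid\dim He_G$.

### 6.1. $N$ is odd

By (3.3), $S^2=I_a^{-1}C_\beta$, and both $H$ and $H^*$ have pairs. By reductions 2 and 3, $a$ and $\beta$ have distinct prime orders $p$ and $p'$, and $I_a,C_\beta\ne\mathrm{id}$. Write $n=pp'q$.

By Proposition 5.1, $\operatorname{Tr}I_{a^{-1}}\in\mathbb Z[\zeta_p]$ is nonzero and divisible by $p$. Above $p'$ it is congruent to $\operatorname{Tr}S^2=0$, so it is also divisible by $p'$. All its conjugates have modulus less than $n$, so it is not divisible by $q$. By Proposition 5.1, no eigenvalue of $R$ has order divisible by $pq$.

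The canonical element for $H^*$ is the flip of $R$. So the dual argument excludes orders divisible by $p'q$. Primes not dividing $n$ are excluded by Lemma 3.2(b), applied to $e_H$. This contradicts Proposition 5.2.

### 6.2. $N$ is even

By Theorem B, $n$ is even. Let $\tau\ne\mathrm{id}$ be the $2$-part of $S^2$, and put $t=\operatorname{Tr}\tau$.

**Step 1: $t$ is an integer and $t\equiv2\pmod4$.**

By (F2) and reduction 3, $G$ and $\Gamma$ do not both have order $2$. For this step assume that $|\Gamma|$ is odd. The map $\theta$ of (F2) is an isometry, and its $2$-part is $\tau$. So $\tau$ is an isometry and $t$ is real. Since $\tau^4=\mathrm{id}$, $t$ is an even integer.

If $|G|=2$, Lemma 2.1(a) gives $\operatorname{Tr}(\tau|_{He_G})\in\{t/2,t\}$. This trace is odd, since $n/2$ is odd. Hence $t/2$ is odd.

If $|G|$ is odd, then $\tau^2=\mathrm{id}$. On the $(-1)$-eigenspace $H_-$, write $\theta=-\theta_0^2$ with $\theta_0$ an isometry of odd order. The form $\langle\theta_0x,y\rangle$ on $H_-$ is nondegenerate and alternating. Thus $t=n-2\dim H_-\equiv2\pmod4$.

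**Step 2: we may assume that $n=2pq$, $|\Gamma|=p$, $p^2\mid t$, $p<q$ and $q\nmid t$.**

Since $t\ne0$, we have $S^2\ne\tau$. Let $p$ be the least odd prime dividing $N$, and write $n=2pq$. After dualizing, $|\Gamma|=p$. As $0<|t|<n$, it suffices to prove $p^2\mid t$.

Suppose first that $|G|=p$. Let $l\in G$ and $\gamma\in\Gamma$ be nontrivial, and put $L(h)=h_1\gamma(h_2)$. Then $\gamma(l)\ne1$. Otherwise the fixed space of $L$, a coideal subalgebra of dimension $n/p$, would be free over $\mathbb CG$ by (F1). Conjugating by $L$ now shows that $h\mapsto\tau(h)l$ has trace zero. Hence, above $p$,
$$t/p=\operatorname{Tr}(\tau|_{He_G})\equiv\operatorname{Tr}(S^2|_{He_G})=0.$$

Now suppose $|G|\ne p$. With $a,\beta$ as in (3.3), put $T=\operatorname{Tr}(\tau C_\beta)$. If $T=0$, then Lemma 2.1(b) for $H^*$ gives $p^2\mid t$.

Assume $T\ne0$. Then $I_a\ne\mathrm{id}$, so $|G|=q$, and $q>p$ by the choice of $p$. Lemma 2.1(b) for $H$ gives $q^2\mid T$. In the extension $\widetilde{H^*}$, the characters $\omega_{\beta w}$ and $\omega_w$ have Schur elements $\pm2T$ and $\pm2t$. Both take the value $1$ on the idempotent $e_G(1-\chi)/2$, which has rank $2p$.

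If these characters coincide, then $2\mid T$. If not, then $m_{\omega_{\beta w}}<2p$, while (4.3) gives $n\mid m_{\omega_{\beta w}}T$. So $2\mid T$ or $p\mid T$. In all cases a conjugate of $T$ has modulus at least $2q^2>n$, which is impossible. This completes Step 2.

From now on let $B=\widetilde H$, of dimension $2n$, with the pair $(aw^{-1},\beta)$. Put
$$e^\pm=e_\Gamma(1\pm\chi)/2,\qquad\mathcal A^\pm=e^\pm\mathcal G(B)_{\mathbb Q}e^\pm.$$
Each $e^\pm$ has rank $2q$, so
$$\sum_\pi m_\pi\operatorname{Tr}\pi(e^\pm)=2q.\tag{6.1}$$
The character $\dim$ contributes to the $+$ sum, and $\omega_w$ to the $-$ sum. Their Schur elements are $2n$ and $\pm2t$. We use the double coset notation for $B$, with $\mathcal A=\mathcal A^+$ and $\kappa=2$. The conclusion of (F5) holds for $B$, by restriction to $H$.

**Step 3: $\delta_j\ge2$ for all $j$.**

Suppose $\delta_j=1$. Restricting to $H$ gives a simple projective $H$-module $X$ that either has dimension $1$, or has dimension $p$ and is stable under left tensoring by $\Gamma$. The first case would make $H$ semisimple.

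In the second case, (F4) gives $X\cong X^{\vee\vee}$. Choose $\psi$ as in (F3), normalized so that $\psi^N=1$. Its $p$ eigenvalues are $4pq$-th roots of unity with sum zero.

Group the eigenvalues by their $q$-parts. Since $p<q$, one of the $q$ groups is empty, so each group has sum zero. Take a group of odd size and subdivide it by $p$-parts. The $p$ resulting sums of fourth roots of unity are equal. They are nonzero, since one has an odd number of terms. So each consists of exactly one term, and $\psi^p$ is scalar.

Therefore $S^{2p}$ is the identity on the Hopf subalgebra of $H^*$ generated by the matrix coefficients of $X$. The corresponding quotient of $H$ is not semisimple, since $P(\mathbb C)$ is a summand of $X\otimes X^\vee$. By reduction 1 it is $H$. Thus $N\mid p$, a contradiction.

**Step 4: $e^+$ is not primitive in $\mathcal G(B)_{\mathbb Z_q}$. Also, $\mathcal A^+$ has no decomposition $\mathbb Q\eta\times\mathcal A_0$ with $e_B\in\mathcal A_0$ and $\eta$ a $q$-integral idempotent of rank $q$.**

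If $e^+$ were primitive, Lemma 5.3 and Step 3 would give $\delta_j=2$ for all $j\ge1$. This contradicts (5.2) and (F5).

Suppose there is such a decomposition. By (2.1), Lemma 5.3 applies to $\mathcal A_0$, and gives $\sum_{j\ge1}\delta_ju_j=2(s-1)$. If $u_j=0$, then $T_j\in\mathbb QT_0+\mathbb Q\eta$, so this happens for at most one $j\ge1$. After renumbering, $u_1=0$ and $\delta_j=2$ for $j\ge2$.

The elements $T_0,T_1$ span a subalgebra. So the modules with composition factors in $O_0\cup O_1$ are the modules of a Hopf quotient of $B$. They include $\chi$ and, by (5.2), $P(\mathbb C)$. The image of $H$ in this quotient is not semisimple, so the quotient is $B$ by reduction 1. Thus $s=1$.

Let $x\in\mathbb Z$ be the eigenvalue of $T_1$ on $\eta$. By (5.1),
$$\delta_0+\delta_1x=0,\qquad\delta_1(k_1-x)=2q.$$
The trace of $T_1$ on $B^*$ is $q(k_1+x)$. It is divisible by $2q$, since $2pT_1\in\mathcal G(B)$. As $x<0$ and $k_1\ge2$, the integer $k_1-x$ is even and greater than $2$. Hence $\delta_1=1$, contradicting Step 3.

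**Step 5: the element $U\in\mathcal K(B)$ has odd dimension.**

Choose a primitive idempotent $\eta\le e^+$ in $\mathcal G(B)_{\mathbb Z_q}$ with $\dim\eta=1$. By Step 4 and (2.1), $\operatorname{rk}\eta=q$.

Since $s\ge1$ and $k_1\ge2$, (5.1) shows that some projective $P$ has dimension prime to $q$. Then $\eta\overline P\eta$ is a unit in the local corner at $\eta$, so $\eta$ lies in the image of $\mathcal K(B)_{\mathbb C}$. By Lemma 4.1(c) and (F1), there is a projective $B$-module of odd dimension $q$.

Since $q\nmid t$, (4.3) gives $q\mid m_{\omega_w}$. Suppose $m_{\omega_w}=2q$. Then $\overline{Z_w}=2t\,e^-$. The coefficient of a simple module in $\overline{Z_w}$ is the trace of $w^{-1}$ on its injective hull. All these traces would lie in $\{0,\pm t/p\}$ and be even. All projective modules would then have even dimension, a contradiction.

Thus $m_{\omega_w}=q$, and $\omega_w(U)=\pm t/(2p)$ is odd. Since $\omega_w\equiv\dim$ above $2$, $\dim U$ is odd.

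**Step 6: a $2$-adic relation.**

Choose a primitive idempotent $\epsilon\le e_\Gamma$ in $\mathcal G(B)_{\mathbb Z_2}$ with $\dim\epsilon=1$. Then $\omega_w(\epsilon)=1$. By Step 5, $\epsilon\overline U\epsilon$ is a unit in the corner at $\epsilon$. Hence $\epsilon=\overline P$ for an idempotent $P\in\epsilon\mathcal K(B)_{\mathbb Z_2}\epsilon$. Moreover, whenever $\pi(\epsilon)\ne0$, the scalar $\pi(U)$ is a $2$-adic unit, so $F_\pi\ne0$. Lemma 3.2(a) gives
$$0=\lambda_-(P)=\sum_{\pi(\epsilon)\ne0}\frac{\pi(\chi)\operatorname{Tr}\pi(\epsilon)}{F_\pi},\qquad\pi(\chi)=\pm1.\tag{6.2}$$

The term for $\dim$ has $p$-adic valuation $-1$, and the term for $\omega_w$ has valuation at most $-2$. So a third representation $\pi$ occurs for which $F_\pi$ has valuation at least $2$. By Lemma 4.2(b), $p^2\mid F_\pi$.

Also $2\mid F_\pi$. Indeed, its $2$-adic valuation is an integer, by (4.3). If that valuation were zero, the central idempotent of $\pi$ would split the corner at $\epsilon$ over a finite extension of $\mathbb Z_2$. But that corner is local with residue field $\mathbb F_2$. Now use Lemma 4.2(b) again.

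Since $2p^2q>2n$, Lemma 4.3 gives $q\nmid F_\pi$. So $q\mid m_\pi$ by (4.3). By (6.1), $m_\pi=q$ and $\operatorname{Tr}\pi(e_\Gamma)=1$.

Suppose $\pi(\chi)=1$. Then (6.1) leaves no room for a distinct Galois conjugate of $\pi$. So $F_\pi$ is an integer prime to $q$, and $\pi$ yields a decomposition excluded in Step 4.

Hence $\pi(\chi)=-1$. By (6.1), $\mathcal A^-$ is two-dimensional, with characters $\omega_w$ and $\pi$. Galois conjugation permutes these, and $F_{\omega_w}$ is rational. So again $F_\pi$ is an integer prime to $q$.

Put $\lambda_H(Q)=\dim Q^\beta$ for projective $H$-modules $Q$. On restrictions of $B$-modules, $\lambda_H=\lambda+\lambda_-$. By (6.2),
$$\lambda_H(P)=\lambda(P)-\lambda_-(P)=\pm\frac1t+\frac2{F_\pi}.\tag{6.3}$$
Thus $\lambda_H(P)$ is rational and $q$-integral. It also lies in $\mathbb Z_2$, by the choice of $P$.

**Step 7: conclusion.**

The automorphism $\tau$ acts on $\mathcal G(H)$ with square the identity. Restrict $\epsilon$, $P$ and $U$ to $H$, and put $\mathcal E=\epsilon\mathcal G(H)_{\mathbb Z_2}\epsilon$.

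Frobenius reciprocity gives
$$\lambda_H(UX)=\lambda(U\cdot\operatorname{Ind}_H^BX)=\operatorname{tr}_HX.$$
Since the pairing $\lambda_H(QX)$ is perfect, $U$ annihilates the radical of $\mathcal G(H)_{\mathbb C}$. As $\epsilon\overline U\epsilon$ is invertible in $\mathcal E$, the algebra $\mathcal E_{\mathbb C}$ is semisimple.

The linear form $f(x)=\lambda_H(Px)$ on $\mathcal E_{\mathbb C}$ is nondegenerate. The computation proving (3.2), applied to $h\in H$ only, gives $f(xy)=f(y\tau(x))$. Therefore $\tau$ is inner on $\mathcal E_{\mathbb C}$. On its $i$-th matrix factor, $\tau$ is conjugation by some $J_i$ with $J_i^2=1$, and $f=\kappa_i\operatorname{Tr}(J_i\,\cdot\,)$. Consequently,
$$\operatorname{Tr}(\tau|_{\mathcal E})=\sum_i(\operatorname{Tr}J_i)^2,\qquad\lambda_H(P)=\sum_i\kappa_i\operatorname{Tr}J_i.\tag{6.4}$$

Restriction identifies $\frac{1+\chi}2\mathcal G(B)_{\mathbb C}$ with $\mathcal G(H)_{\mathbb C}^\tau$. Evaluating $f$ on primitive idempotents of $\mathcal E_{\mathbb C}^\tau$ therefore shows that $\kappa_i=\pm2/F_{\pi_i}$, for some $\pi_i$ with $\pi_i(\chi)=1$. The factor belonging to $\dim$ contributes $1$ and $1/n$ to the two sums in (6.4).

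We claim that $\operatorname{Tr}(\tau|_{\mathcal E})\le2$. A $\tau$-stable $\Gamma$-double coset of simple $H$-modules has odd size, so it contains a $\tau$-stable module. Extending that module to $B$ gives a nonzero element of $\mathcal A^-$, and distinct double cosets give independent elements. So there are at most two such double cosets. Thus $e_\Gamma\mathcal G(H)_{\mathbb Z_2}e_\Gamma$ is a sum of free $\mathbb Z_2[\mathbb Z/2]$-modules and at most two trivial ones. By Krull–Schmidt, so is its direct summand $\mathcal E$. This proves the claim.

Hence at most one other factor contributes to (6.4), and it has $\operatorname{Tr}J_i=\pm1$. Such a factor exists, because $1/n\notin\mathbb Z_2$. So
$$\lambda_H(P)=\frac1{2pq}\pm\frac2{F_{\pi'}}$$
for some $\pi'\ne\dim$ with $\pi'(\chi)=1$.

By (6.3), $F_{\pi'}$ is a rational integer. Integrality of $\lambda_H(P)$ at $2$ and $q$ forces $\pm F_{\pi'}=4qk$, with $k$ odd. Lemma 4.3 gives $|k|\le p$. Now
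$$\lambda_H(P)=\frac{k+p}{2pqk}$$
is $q$-integral, so $q\mid k+p$. But $k+p$ is even and $0\le k+p\le2p<2q$. Hence $k=-p$, and $|F_{\pi'}|=\dim B$.

By Lemma 4.3, $\pi'=\omega_y$ for a central grouplike $y\ne1$. Since $\chi(y)=1$, we have $y\in H$. The proper Hopf quotient $H/(y-1)H$ is semisimple, and it is a direct factor of the algebra $H$. So the trivial $H$-module is projective, and $H$ is semisimple. This contradiction proves Theorem A. ∎
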